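\documentclass[12pt]{amsart}
\usepackage{amssymb}
\makeatletter
\renewcommand{\thesubsection}{\thesection(\@roman\c@subsection)}
\makeatother
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\s}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\MM}{\mathcal M}
\newcommand{\UU}{\mathcal U}
\newcommand{\BB}{\mathcal B}
\newcommand{\U}{\mathrm U}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Spinc}{\mathrm{Spin}^c}
\newcommand{\SW}{\operatorname{SW}}
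\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Res}{\operatorname*{Res}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\reg}{\mathrm{reg}}

\begin{document}
\title{Finite groups acting smoothly on the $K3$ surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
S.~Mukai classified the finite groups of symplectic automorphisms of complex $K3$ surfaces. We prove that his classification holds for smooth actions: a finite group acts smoothly and effectively on $K3$, trivially on $H^+$, if and only if it is a subgroup of the Mathieu group $M_{23}$ with at least five orbits. The fixed points are isolated with isotropy in $\SU(2)$, and the rational cohomology is the same representation as in the holomorphic case. The main tool is a localization formula for $\U(3)$-monopoles with three spinors, which gives nonlinear relations among equivariant Seiberg-Witten invariants.
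\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

V.~Nikulin and S.~Mukai classified the finite groups of automorphisms of complex $K3$ surfaces which preserve the holomorphic $2$-form \cite{Ni,Mu}. Their starting point is that such an automorphism has isolated fixed points, at which it acts through $\SU(2)$. Nothing of the kind holds for locally linear actions. For example, A.~L.~Edmonds constructed homologically trivial locally linear actions of $\Z_p$ on $K3$ for all primes $p>3$ \cite{E1}. It is a long-standing question whether smooth actions on $K3$ resemble holomorphic ones or locally linear ones; see \cite{E2,FL}.

For involutions, much is known. T.~Matumoto and D.~Ruberman excluded homologically trivial ones \cite{Mat,Ru}, J.~Bryan studied those with isolated fixed points \cite{Br}, and N.~Nakamura constructed nonsmoothable ones on $K3$ and $K3\#K3$ \cite{Na}. B.~Farb and E.~Looijenga showed that a smooth involution of $K3$ which is trivial on $H^+$ has the fixed point data of a Nikulin involution \cite{FL}.

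For odd primes, X.~Liu and Nakamura used F.~Fang's mod $p$ vanishing theorem \cite{Fa} to obstruct a pseudofree $\Z_3$-action \cite{LN}. W.~Chen and S.~Kwasik excluded homologically trivial actions which preserve a symplectic form \cite{CK}. Recently D.~Baraglia determined the possible fixed point data of actions of prime order which preserve an almost complex structure \cite{Ba2}. His list contains non-holomorphic cases, for every odd prime, whose existence is left open.

In this paper, we obtain the analogue of Mukai's classification for smooth actions, without assuming any invariant geometric structure.

We first fix some terminology. Let a finite group $G$ act smoothly on a closed oriented $4$-manifold $X$, preserving the orientation and a metric. We call the action \emph{$H^+$-trivial} if $G$ acts trivially on the space $H^+$ of self-dual harmonic forms. This does not depend on the metric. A holomorphic action on a $K3$ surface is $H^+$-trivial exactly when it is symplectic, that is, when it preserves the holomorphic $2$-form. A fixed point $x$ of $g\in G$ is \emph{of symplectic type} if $g$ acts trivially on $\Lambda^+_x$. Equivalently, $g$ acts on $T_xX\cong\C^2$ through $\SU(2)$. Following Mukai, put
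$$
\varepsilon(n)=24\Big(n\prod_{p\mid n}\big(1+\tfrac1p\big)\Big)^{-1}.
$$
The symbol $K3$ always refers to the standard smooth structure.

\begin{Theorem}\label{thm:main}
Let a finite group $G$ act smoothly, effectively and $H^+$-trivially on $K3$. Then the following hold.
\begin{enumerate}
\item An element of order $n>1$ has exactly $\varepsilon(n)$ fixed points, and all of them are of symplectic type.
\item $G$ is isomorphic to a subgroup of the Mathieu group $M_{23}$ which has at least five orbits on the $24$ letters.
\item $G$ acts by symplectic automorphisms on a complex $K3$ surface whose rational cohomology is isomorphic, as a $\Q[G]$-module, to that of the given action.
\end{enumerate}
\end{Theorem}

By Mukai's examples, all the groups in (2) occur. Thus the groups with a smooth effective $H^+$-trivial action on $K3$ are exactly the subgroups of his eleven maximal groups, the largest of which has order $960$. For arbitrary smooth actions we obtain the following.

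\begin{Corollary}\label{cor:all}
A finite group of diffeomorphisms of $K3$ acts faithfully on $H^2$, and it has a normal subgroup from Mukai's list whose quotient is a subgroup of $\SO(3)$. The nonabelian finite simple groups which act smoothly and effectively on $K3$ are exactly $A_5$, $A_6$ and $\mathrm{PSL}_2(\F_7)$.
\end{Corollary}

The heart of the matter is the case of odd prime order. We need it for some other homotopy $K3$ surfaces as well. We write $\SW(K)$ for the Seiberg-Witten invariant of the $\Spinc$-structure with first Chern class $K$.

\begin{Theorem}\label{thm:prime}
Let $p$ be an odd prime, and let $X$ be a smooth homotopy $K3$ surface such that
\begin{equation}\label{eq:hyp}
\SW(0)\not\equiv0,\qquad \SW(K)\equiv 0\ \text{ for all }K\neq0\pmod p .
\end{equation}
Then every smooth effective $H^+$-trivial action of $\Z_p$ on $X$ has exactly $24/(p+1)$ fixed points, all of symplectic type.
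\end{Theorem}

\begin{Remark}
The standard $K3$ satisfies \eqref{eq:hyp} for all $p$. Hence a locally linear $\Z_p$-action on $K3$ which fixes a positive definite $3$-plane in $H^2$ pointwise is nonsmoothable unless it has Nikulin's fixed point data. The same holds for every smooth structure satisfying \eqref{eq:hyp}.
\end{Remark}

The proof of Theorem~\ref{thm:prime} uses the Seiberg-Witten equations with gauge group $\U(3)$ and three spinors. Their moduli space need not be compact. We show, however, that for a large perturbation it has an open and closed part which is compact up to bubbling. A torus rotates the three spinors, and its fixed points are triples of ordinary monopoles. Localization then gives relations which are cubic in the equivariant Seiberg-Witten invariants. One relation determines the equivariant index of the Dirac operator. A second one shows that $\Z_p$ acts on $\Lambda^+_x$ in the same way at all fixed points $x$. Together they prove the theorem.

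Localization on moduli spaces of nonabelian monopoles goes back to V.~Pidstrigach and A.~Tyurin \cite{PT} and to P.~Feehan and T.~Leness \cite{FeL}. Equations with several spinors were studied by Bryan and R.~Wentworth \cite{BW}. The choice of as many spinors as the rank is modelled on nonabelian vortices \cite{HT} and on torus localization for Quot schemes \cite{MO}. We need no gluing theorem for bubbles, because we prove directly that the fixed components which contain bubbles do not affect our relations.

Section~\ref{sec:sw} recalls the equivariant Seiberg-Witten invariants. Section~\ref{sec:mono} proves the localization formula, and Section~\ref{sec:proof} deduces Theorem~\ref{thm:prime}. In Section~\ref{sec:app}, we treat elements of composite order and Sylow $2$-subgroups, and prove Theorem~\ref{thm:main} and Corollary~\ref{cor:all}.

\section{Equivariant Seiberg-Witten invariants}\label{sec:sw}

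This section collects the facts we need from \cite{Ba1}. Here and in Section~\ref{sec:mono}, $X$ is a closed oriented simply connected smooth $4$-manifold with $b_+=3$, and $G=\Z_p$, with $p$ an odd prime, acts smoothly, effectively and $H^+$-trivially on $X$. Cohomology has coefficients in $\F_p$ unless otherwise indicated.

\subsection{Basic properties}

The even cohomology of $BG$ is $\F_p[v]$, and the character $\C_j$ of weight $j\in\F_p$ has Euler class $jv$. For a virtual representation $V=\sum k_j\C_j$, put
$$
e_V(x)=\prod_{j\in\F_p}(x+jv)^{k_j}.
$$
A \emph{$G$-$\Spinc$-structure} is a $\Spinc$-structure with a lift of the action. Every invariant $\Spinc$-structure has such lifts. If $\s$ is one, let $D(\s)=\sum k_j\C_j$ be the index of its Dirac operator, and put $e_\s=e_{D(\s)}$. The virtual dimension of its moduli space is $d(\s)=2\sum k_j-4$.

Since $b_+^G=3$, there is no dependence on a chamber. The equivariant Seiberg-Witten invariant, which is extracted from the equivariant Bauer-Furuta invariant \cite{BF}, is an $\F_p[v]$-linear map
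$$
\phi_\s\colon \F_p[v,x]\to\F_p[v],\qquad \deg x=2,
$$
of degree $-d(\s)$. It has the following properties \cite[\S1]{Ba1}.

\begin{enumerate}
\item[(P1)] The restriction of $\phi_\s(x^k)$ to $B=S^{2n+1}/G$ is the families Seiberg-Witten invariant of $S^{2n+1}\times_GX\to B$. If $d(\s)\geq0$, then $\phi_\s(x^{d(\s)/2})$ is the ordinary invariant modulo $p$.
\item[(P2)] A change of lift translates $x$ by a multiple of $v$. There are only finitely many $\s$ with $\phi_\s\neq0$. For the conjugate structure, $\phi_{\bar\s}(P(x))=\pm\phi_\s(P(-x))$.
\item[(P3)] Let $\overline{\SW}_j(\s)$ be the reduced invariant, which is defined by the solutions that are invariant under the lift twisted by the $j$-th character. It is a Seiberg-Witten invariant of the orbifold $X/G$, and it vanishes if $k_j<2$. Then
$$
\phi_\s(P)=\sum_{j}\overline{\SW}_j(\s)\Res_{x=-jv}\frac{(x+jv)P(x)}{e_\s(x)}\,dx .
$$
\item[(P4)] For an equivariant connected sum $X\#Y$ at a fixed point, with $b_1(Y)=b_+(Y)=0$, we have $\phi_{\s\#\ft}(P)=\pm\phi_\s(QP)$ for a polynomial $Q$. If $D(\ft)=-V$ for an actual representation $V$, then $Q=e_V$.
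\end{enumerate}

All our identities are homogeneous, so we often put $v=1$. By (P3), $\phi_\s$ then factors through $\F_p[x]/\prod_j(x+j)^N$ for some $N$. It is therefore a sum of components, one for each $j\in\F_p$. We call the set of $j$ with nonzero component the \emph{support} of $\phi_\s$. If $j$ lies in the support, then $k_j\geq2$.

\subsection{Blow-ups}

\begin{Lemma}\label{lem:blow}
Suppose that $X^G\neq\emptyset$, and let $\s$ be a $G$-$\Spinc$-structure. There is an arithmetic progression $j_0,j_1,\dots$ in $\F_p$, with nonzero difference, which has the following property. For each $n\geq0$ there is an equivariant connected sum $X_n=X\#n\overline{\CP}{}^2$, with $G$ acting trivially on the new cohomology classes, and there are extensions $\s'$, $\s''$ of $\s$ to $X_n$ such that
$$
\phi_{\s'}=\pm\phi_\s,\quad e_{\s'}=e_\s,\qquad
\phi_{\s''}(P)=\pm\phi_\s(Q_nP),\quad e_{\s''}=e_\s/Q_n ,
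$$
where $Q_n=\prod_{k<n}(x+j_kv)$.
\end{Lemma}

\begin{proof}
Near a fixed point, choose complex coordinates $(z_1,z_2)$ in which the action is diagonal and $z_1$ has nonzero weight. There $\s$ is the canonical $\Spinc$-structure twisted by a character $\C_{j_0}$. Blow up $n$ times, each time at the point over the origin which lies on the proper transform of $\{z_2=0\}$. Let $E_1,\dots,E_n$ be the total exceptional divisors.

Define $\s'$ near the exceptional set as the canonical structure twisted by $\C_{j_0}$, and put $\s''=\s'\otimes\mathcal O(-\sum E_k)$. The direct images of $\mathcal O$ and $\mathcal O(-\sum E_k)$ are $\mathcal O$ and the ideal $(z_1^n,z_2)$, and the higher direct images vanish. So the new summand contributes $0$ to the index of $\s'$, and contributes $-\C_{j_0}\otimes\langle1,z_1,\dots,z_1^{n-1}\rangle$ to the index of $\s''$. Now apply (P4).
\end{proof}

\section{$\U(3)$-monopoles}\label{sec:mono}

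In this section, we prove the relations among the invariants $\phi_\s$ on which the paper rests.

\subsection{The localization formula}

Fix $G$-$\Spinc$-structures $\s_1,\s_2,\s_3$ and equivariant line bundles $L_1,L_2,L_3$. Put $E=L_1\oplus L_2\oplus L_3$. A \emph{splitting} is a triple $\lambda=(L_1',L_2',L_3')$ of classes in $H^2(X;\Z)$, not necessarily invariant, such that
$$
\sum L_i'=c_1(E),\qquad \ell(\lambda):=\tfrac12\Big(\sum L_i'^2-\sum c_1(L_i)^2\Big)\geq0 .
$$
Thus $c_2(\bigoplus L_i')=c_2(E)-\ell(\lambda)$. The \emph{principal} splitting is the one given by $(L_1,L_2,L_3)$.

Define the \emph{order} $\nu(\ft)$ of a $\Spinc$-structure $\ft$ as follows. If $\SW(\ft)\not\equiv0\pmod p$, put $\nu(\ft)=0$. Otherwise, put $\nu(\ft)=1$ if $\ft$ is invariant and $\phi_\ft\neq0$, and $\nu(\ft)=\infty$ in the remaining cases. We use the convention $v^\infty=0$.

For an equivariant line bundle $L$, let $\A(L)\in R(G)$ be the index of
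$$
d+d^*\colon\Omega^0(L)\oplus\Omega^+(L)\to\Omega^1(L).
$$
If $L$ is trivial, then $\A(L)=4\C_0$. Let $m_1,m_2,m_3$ be variables of degree $2$, and put $a_i=x_i-m_i$. For $f\in\F_p[v,x]$, define
\begin{equation}\label{eq:Z}
Z(f)=\Big(\bigotimes_{i=1}^3\phi_{\s_i\otimes L_i}\Big)
\left[f(x_1+x_2+x_3)\,
\frac{\prod_{i<l}e_{\A(L_iL_l^{-1})}(a_i-a_l)}{\prod_{i\neq l}e_{\s_l\otimes L_i}(a_i+m_l)}\right].
\end{equation}
Here the bracket is expanded in powers of $x_i$ and $v$, and the $i$-th functional is applied to $x_i$. The result is a power series in $v$ whose coefficients lie in $\F_p[m_1,m_2,m_3][(m_i-m_l)^{-1}]$. By (P3), it is the expansion of a rational function.

\begin{Theorem}\label{thm:loc}
Let $1\leq N\leq\infty$. Suppose that $\sum_i\nu(\s_i\otimes L_i')\geq N$ for every splitting other than the principal one. Then the coefficient of $v^k$ in $Z(f)$ is a polynomial in $m_1,m_2,m_3$ for every $k<N$. In particular, if $N=\infty$, then $Z(f)$ is a polynomial.
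\end{Theorem}

The last assertion follows from the first by homogeneity. The proof of the first occupies the rest of this section.

\subsection{The equations and a gap estimate}

Fix an invariant metric, invariant connections on the spinor bundles $S_l^\pm$ of $\s_l$, and a nonzero self-dual harmonic form $\omega$, which is automatically invariant. A \emph{configuration} consists of a unitary connection $A$ on $E$ and a triple $\Psi=(\Psi_1,\Psi_2,\Psi_3)$ with $\Psi_l\in\Gamma(S_l^+\otimes E)$. Let $\rho$ denote Clifford multiplication, and define $\mu(\Psi)\in\Omega^+(\mathfrak u(E))$ by $\langle\mu(\Psi),b\rangle=\langle\rho(b)\Psi,\Psi\rangle$. For $r>0$, consider the equations
\begin{equation}\label{eq:mono}
D_A\Psi=0,\qquad F_A^+=\mu(\Psi)-r\varpi,\qquad\text{where }\varpi=i\omega\otimes\mathrm{id}_E .
\end{equation}
The group $G$ acts on solutions modulo gauge. So does the torus $T=(S^1)^3$, by rotating the $\Psi_l$.

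A configuration is \emph{split} if $(E,A)$ is a sum of line bundles $L_l'$ with connections and $\Psi_l\in\Gamma(S_l^+\otimes L_l')$. For a split configuration, \eqref{eq:mono} consists of the three perturbed Seiberg-Witten equations for the structures $\s_l\otimes L_l'$.

We say that $\Psi$ \emph{spans} at a point $y$ if the vectors $\langle\Psi_l(y),\sigma\rangle$, for $\sigma\in(S^+_l)_y$ and $l=1,2,3$, span $E_y$. All norms without subscript are $L^2$ norms.

\begin{Lemma}\label{lem:gap}
There is a constant $C_0$ such that the following hold for all large $r$, on every rank $3$ bundle with the same $c_1$ as $E$.
\begin{enumerate}
\item If a solution satisfies $\|\Psi\|^2\leq r^{3/2}$, then $\|\Psi\|^2\leq C_0r$, each $\Psi_l$ is nonzero, and $\Psi$ spans at some point.
\item Every split solution satisfies $\|\Psi\|^2\leq r^{3/2}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
At a point where $\omega\neq0$, the eigenlines of $\rho(i\omega)$ split each $S_l^+$, and $\Psi$ becomes a pair $\alpha,\beta$ of $3\times3$ matrices whose $l$-th columns come from $\Psi_l$. Label the eigenlines so that the component of $\mu(\Psi)$ along $\omega$ is a positive multiple of $\alpha\alpha^*-\beta\beta^*$. The orthogonal component is a multiple of $\alpha\beta^*$.

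If $\alpha\alpha^*-\beta\beta^*$ is close to the identity, then $\alpha\alpha^*\geq\frac12$, so the square matrix $\alpha$ has a bounded inverse. If moreover $\alpha\beta^*$ is small, then $\beta$ is bounded, and hence so is $\alpha$. By scaling, there are constants $c,C_1>0$ such that
\begin{equation}\label{eq:pt}
|\mu(\Psi)-r\varpi|<cr|\omega|\quad\Longrightarrow\quad\alpha\text{ is invertible and }|\Psi|^2\leq C_1r .
\end{equation}

Put $M=\|\Psi\|^2$. Below, $C$ denotes constants independent of $r$ and of the solution. The Weitzenb\"ock formula gives $\|\nabla_A\Psi\|^2+\int\langle F_A^+,\mu(\Psi)\rangle\leq CM$. We have $\mu(\Psi)=F_A^++r\varpi$, and $\int\langle F_A^+,\varpi\rangle$ depends only on $c_1(E)\cdot[\omega]$. Hence
\begin{equation}\label{eq:energy}
\|\nabla_A\Psi\|^2+\|F_A^+\|^2\leq C(r+M).
\end{equation}

Suppose that $M\leq r^{3/2}$, and let $\Omega$ be the set where $|F_A^+|\geq cr|\omega|$. For every $t>0$,
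$$
\operatorname{vol}\Omega\leq\operatorname{vol}\{|\omega|<t\}+Ct^{-2}r^{-1/2}.
$$
The zero set of $\omega$ has measure zero, so $\operatorname{vol}\Omega\to0$ uniformly as $r\to\infty$. In particular $\Omega\neq X$, and $\alpha$ is invertible somewhere. By \eqref{eq:pt}, the function $h=\max(|\Psi|-\sqrt{C_1r},0)$ vanishes outside $\Omega$. The inequalities of H\"older, Sobolev and Kato, together with \eqref{eq:energy}, give
$$
M\leq Cr+2\|h\|^2\leq Cr+2(\operatorname{vol}\Omega)^{1/2}\|h\|_{L^4}^2\leq Cr+C(\operatorname{vol}\Omega)^{1/2}(r+M).
$$
This proves (1).

For a split solution, $|\Psi|^2\leq C|\mu(\Psi)|$. So \eqref{eq:energy} gives $M\leq C(r+\|F_A^+\|)\leq C(r+\sqrt M)$, which proves (2).
\end{proof}

From now on, we fix such an $r$ with $C_0r<r^{3/2}$.

\subsection{Perturbations and compactness}

We work with configurations of Sobolev class $L^2_\kappa$, for a fixed large $\kappa$. Let $R_A=(1+\nabla_A^*\nabla_A)^{-1}$ act on sections of $E$. Choose countable $G$-invariant families of smooth sections $\sigma$ of each $S^+_l$, and of smooth functions $g$. We require that each family has $C^\infty$-dense linear span and summable $C^\kappa$ norms. Put
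$$
u_\sigma=R_A\langle\Psi_l,\sigma\rangle,\qquad w_{\sigma,g}=R_A(g\,u_\sigma).
$$
We write $w_k$ for the $w_{\sigma,g}$, and regard $u=(u_\sigma)$ and $w=(w_k)$ as sections of $E\otimes\ell^2$.

Let $\Pi$ be the Hilbert space of square-summable families $\pi=(\chi_{kl},\xi_{kk'})$, where $\chi_{kl}$ is a section of $S_l^-$ and $\xi_{kk'}$ is a complex self-dual form, all of class $L^2_{\kappa-1}$. The perturbed equations are
\begin{equation}\label{eq:pert}
\begin{aligned}
D_A\Psi_l&=\sum_k\chi_{kl}\otimes w_k,\\
F_A^+&=\mu(\Psi)-r\varpi+\sum_{k,k'}\big(\xi_{kk'}\,w_kw_{k'}^*-\bar\xi_{kk'}\,w_{k'}w_k^*\big).
\end{aligned}
\end{equation}
The new terms are smooth in the configuration and have compact derivative. The group $G\times T$ acts linearly on $\Pi$ so that \eqref{eq:pert} is equivariant. We have $\Pi^T=\Pi_1\oplus\Pi_2\oplus\Pi_3$, where $\Pi_l$ involves only $S_l^-$ and the $w_k$ made from $\Psi_l$. On split configurations, $\Pi_l$ perturbs only the $l$-th Seiberg-Witten equation.

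Let $\UU$ be the set of configurations for which every $\Psi_l$ is nonzero and the $u_\sigma$ span $E$ at some point.

\begin{Lemma}\label{lem:span}
The set $\UU$ contains every configuration with all $\Psi_l\neq0$ which is either split or has $\Psi$ spanning at some point. On $\UU$, the $w_k$ span every fiber of $E$. Consequently the gauge group acts freely on $\UU$, and the derivative of \eqref{eq:pert} with respect to $\pi$ is onto.
\end{Lemma}

\begin{proof}
Let $O\subset X$ be a nonempty open set and $y\in X$. As $b$ ranges over the sections supported in $O$, the vectors $(R_Ab)(y)$ span $E_y$. Otherwise the Green's function with pole at $y$, applied to some nonzero vector, would vanish on $O\setminus\{y\}$, contrary to unique continuation. Apply this with $O$ a set on which $\Psi$ spans, or to each line bundle in the split case, to get the first assertion. Apply it with $O$ a set on which the $u_\sigma$ span to get the second. A gauge transformation which fixes the configuration fixes all the $w_k$, so it is trivial. Finally, finitely many $w_k$ span all the fibers, so the perturbation terms take every value of class $L^2_{\kappa-1}$.
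\end{proof}

An \emph{ideal solution of level} $\ell\geq0$ is a triple $(\pi,[A,\Psi],\mathbf z)$. Here $\mathbf z\in\Sym^\ell X$, and $[A,\Psi]$ is a gauge equivalence class of solutions of \eqref{eq:pert} on the bundle with Chern classes $c_1(E)$ and $c_2(E)-\ell$. The ideal solutions carry the usual metrizable Uhlenbeck topology \cite[\S4.4]{DoK}.

\begin{Lemma}\label{lem:cpt}
The ideal solutions with $\pi$ in a compact set and $\|\Psi\|\leq C$ form a compact space. The function $\|\Psi\|$ is continuous, and the condition $(A,\Psi)\in\UU$ is open.
\end{Lemma}

\begin{proof}
By Kato's inequality, $|u|\leq C(1+\Delta)^{-1}|\Psi|$ and $|w|\leq C(1+\Delta)^{-2}|\Psi|$, where $\Delta$ is the nonnegative scalar Laplacian. Hence $\|u\|$ and $\sup|w|$ are bounded in terms of $\|\Psi\|$. The Weitzenb\"ock formula, in which the quartic term $|\mu(\Psi)|^2$ has the good sign, and the equations for $u$ and $w$ give
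\begin{align*}
\tfrac12\Delta|\Psi|^2+|\nabla_A\Psi|^2&\leq C|\Psi|\,(|\Psi|+|w|+|\nabla_Aw|),\\
\tfrac12\Delta|w|^2+|\nabla_Aw|^2&\leq C|u||w|,\qquad\quad
\tfrac12\Delta|u|^2\leq C|\Psi||u|.
\end{align*}
So $h=|\Psi|^2+|u|^2+|w|^2$ satisfies $\Delta h\leq Ch$, and the mean value inequality bounds $\sup h$. Thus $F_A^+$ is uniformly bounded. The Chern-Weil formula now bounds $\ell$ and $\|F_A\|$.

With these bounds, Uhlenbeck's argument applies in its form for connections with bounded $F_A^+$; see \cite{Uh} and \cite[\S3]{Kr}. A subsequence converges, modulo gauge, off a finite set. The limit extends over this set, and at each point of it $c_2$ drops by a positive integer. The fields $(A,\Psi,u,w)$ satisfy a local elliptic system, so the convergence off the finite set improves to $L^2_\kappa$. The limits of $\Psi$, $u$ and $w$ are bounded and have square-integrable derivatives. Since points have zero capacity, they satisfy their equations on all of $X$. In particular, the limits of $u$ and $w$ are the sections attached to the limiting configuration.

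The last two assertions follow from the uniform bound on $\Psi$ and the convergence of $\Psi$ and $u$ off the finite set.
\end{proof}

\subsection{Integration}

Fix $n$, put $B=S^{2n+1}/G$, and write $Y_B=S^{2n+1}\times_GY$ for a $G$-space $Y$. We use \v Cech cohomology, and identify $H^*(BT)$ with $\F_p[m]=\F_p[m_1,m_2,m_3]$.

For a finite-dimensional $G\times T$-invariant subspace $W\subset\Pi$, let $\MM(W)$ be the space of ideal solutions in $\UU$ with $\pi\in W$. It is locally compact by Lemma~\ref{lem:cpt}. We define an $H^*(B)[m]$-linear map on equivariant cohomology with compact supports,
$$
\int_W\colon H^*_{T,c}(\MM(W)_B)\to H^*(B)[m].
$$
The construction is the usual one for a compactification with boundary of codimension two; compare \cite{IP}.

Approximate $B\times BT$ by $Q=B\times(\CP^k)^3$, and form the associated family of equations over $Q$. Add to $\pi\in W$ a small generic section of the bundle over $Q$ with fiber $\Pi$. By Lemma~\ref{lem:span} and the Sard-Smale theorem, the solutions in $\UU$ on each bundle form a manifold of the expected dimension. Lowering $c_2$ by $\ell$ decreases the index of the anti-self-duality operator by $12\ell$, and increases the real index of each of the three Dirac operators by $2\ell$. Since $\Sym^\ell X$ has dimension $4\ell$, the stratum of level $\ell$ has codimension
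\begin{equation}\label{eq:codim}
12\ell-6\ell-4\ell=2\ell .
\end{equation}
The top stratum is oriented by the determinant line. Indeed, the gauge group is connected, because $H^i(X;\pi_i(\U(3)))=0$ for all $i$; moreover $T$ is connected and $G$ has odd order. So the perturbed space has a fundamental class, which can be evaluated on cohomology classes with compact support.

By Lemma~\ref{lem:cpt} and the continuity of \v Cech cohomology, a compactly supported class on the unperturbed space extends, with proper support, over all sufficiently small perturbations. Two extensions agree for still smaller perturbations. Evaluate the extension on the fundamental class. A generic path of sections gives a cobordism which again satisfies \eqref{eq:codim}, so the result is independent of choices. Doing this for the products of the class with all classes from $Q$, applying Poincar\'e duality on $Q$, and letting $k\to\infty$, we obtain $\int_W$.

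Two properties follow from the construction. First, let $\tau_W$ be the pullback of the equivariant Thom class of $W$. By transversality,
\begin{equation}\label{eq:thom}
\int_W\tau_W\,h=\int_0h\qquad\text{for }h\in H^*_{T,c}(\MM(0)_B).
\end{equation}
Second, on an open part of the top stratum where $\MM(W)$ is cut out transversally, $\int_W$ is ordinary integration along the fibers over $B$.

We need one tautological class. Since $b_1(X)=0$, the identifications of the determinant bundle of an ideal solution with $\det E$ which put $\det A$ in Coulomb gauge form a circle. The connection $\det A$ does not bubble, so these circles form a $G\times T$-equivariant circle bundle over $\MM(W)$. Let $a\in H^2_T(\MM(W)_B)$ be the equivariant first Chern class of the corresponding universal determinant line.

\subsection{Completion of the proof}

We begin with a lemma on the ordinary Seiberg-Witten equations. Let $\ft=\s_l\otimes L'$, and suppose that its equations, with the perturbation $r\omega$, have no reducible solution. Let $\BB$ be the space of irreducible configurations modulo gauge, for all the $\Spinc$-structures in the $G$-orbit of $\ft$. For a $G$-invariant subspace $W\subset\Pi_l$, let $V(W)\subset W\times\BB$ be the space of solutions. If $W$ is finite-dimensional, its Thom class pulls back to a compactly supported class $\tau\in H^*_c(V(W)_B)$.

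\begin{Lemma}\label{lem:div}
If $W$ is large enough, then $\tau$ is divisible by $v^{\nu(\ft)}$ in $H^*_c(V(W)_B)$.
\end{Lemma}

\begin{proof}
Let $V(W)^\reg$ be the open set where $V(W)$ is cut out transversally. For large $W$, it contains the compact moduli space $V(0)$. Then $\tau$ comes from the oriented manifold $V(W)^\reg_B$, where it is Poincar\'e dual to the virtual fundamental class $[V(0)_B]$. We claim that
\begin{equation}\label{eq:colim}
\varinjlim_W H_*(V(W)^\reg_B)\to H_*(\BB_B)
\end{equation}
is an isomorphism.

By the argument of Lemma~\ref{lem:span}, the projection $V(\Pi_l)\to\BB$ is a bundle of affine Hilbert spaces, hence a homotopy equivalence. The other projection $q\colon V(\Pi_l)\to\Pi_l$ is a Fredholm map. Given a compact invariant subset $K\subset V(\Pi_l)$, choose a finite-dimensional invariant subspace $W_0$ transverse to $q$ along $K$. Then $V(\Pi_l)\to\Pi_l/W_0$ is a submersion near $K$. Choose $W\supset W_0$ so large that the orthogonal projection to $W$ moves $q(K)$ very little. Lifting the straight-line homotopy horizontally deforms $K$ equivariantly into $V(W)^\reg$, and fixes the points which already lie in $V(W)$. Applying this to cycles and to chains proves the claim.

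Suppose that $\ft$ is invariant. Then $\BB_B\simeq B\times\CP^\infty$. By (P1), the K\"unneth components of the image of $[V(0)_B]$ are Poincar\'e dual to the classes $\phi_\ft(x^k)$. These have even degree, and the one of degree zero is $\SW(\ft)$. So the image is the cap product of $v^{\nu(\ft)}$ with a homology class.

If $\ft$ is not invariant, the family is a product over $S^{2n+1}$, and the image vanishes when $\SW(\ft)\equiv0\pmod p$.

The map \eqref{eq:colim} commutes with cap product by $v$. So in both cases the same divisibility holds in $H_*(V(W)_B^\reg)$ for large $W$. Poincar\'e duality and extension by zero prove the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:loc}]
Let $\mathcal Z\subset\MM(0)$ be the subset where $\|\Psi\|^2\leq r^{3/2}$. By Lemmas~\ref{lem:gap}, \ref{lem:span} and \ref{lem:cpt}, it is compact and open, and it contains all split ideal solutions of \eqref{eq:mono}. Let $h$ be the class which equals $f(a+m_1+m_2+m_3)$ on $\mathcal Z_B$ and is zero elsewhere. Then
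\begin{equation}\label{eq:poly}
\int_0h\in H^*(B)[m].
\end{equation}
We compute this integral by localization.

\smallskip\noindent
\emph{Step 1. The fixed points.}
The stabilizer $H\subset T$ of a point of $\MM(W)$ acts on the underlying bundle by parallel automorphisms, and $\Psi_l$ lies in the eigenbundle for the $l$-th coordinate character. If the three characters are distinct on $H$, then the configuration is split. Otherwise $H$ lies in the kernel of a character with Euler class $m_i-m_l$.

By the localization theorem \cite[III.3]{tD}, restriction from $H^*_{T,c}(\MM(W)_B)$ to the split locus becomes an isomorphism after inverting the classes $m_i-m_l$. The split locus is a disjoint union of open and closed pieces indexed by the $G$-orbits of splittings. So, after localization, $h$ is a finite sum $\sum h_\lambda$. Here $h_\lambda$ restricts to $h$ on the piece of $\lambda$ and to zero on the other pieces.

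If the piece of $\lambda$ in $\mathcal Z$ is nonempty, then none of its three Seiberg-Witten equations has a reducible solution. Otherwise we would obtain a split solution with some $\Psi_l=0$, contrary to Lemma~\ref{lem:gap}.

\smallskip\noindent
\emph{Step 2. The non-principal splittings.}
Let $\lambda=(L_i')$ be a non-principal splitting whose piece is nonempty. Choose $W_l\subset\Pi_l$ as in Lemma~\ref{lem:div} for $\s_l\otimes L_l'$, and put $W=W_1\oplus W_2\oplus W_3$. The piece of $\lambda$ in the split locus of $\MM(W)$ is an open and closed subset of
$$
V(W_1)\times V(W_2)\times V(W_3)\times\Sym^{\ell(\lambda)}X .
$$
The class $\tau_Wh_\lambda$ restricts to $\tau_1\tau_2\tau_3f(a+\sum m_i)$ on this piece, and to zero on the others. By Lemma~\ref{lem:div}, this restriction is divisible by $v^N$. Since restriction is an isomorphism after localization, $\tau_Wh_\lambda$ is itself divisible by $v^N$. By \eqref{eq:thom}, so is $\int_0h_\lambda$.

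\smallskip\noindent
\emph{Step 3. The principal splitting.}
Its piece has level zero, and is the product of the moduli spaces for the $\s_i\otimes L_i$. If it is empty, then one of the $\phi_{\s_i\otimes L_i}$ vanishes, and $Z(f)=0$. Otherwise, choose an invariant $W\subset\Pi$ such that $\MM(W)$ is a manifold, cut out transversally, near this compact piece. We may take $h_\lambda$ to be supported there.

By \eqref{eq:thom} and the localization formula on a manifold \cite{AB2}, $\int_0h_\lambda$ is, up to sign, the integral of $h/e(\mathcal N)$ over the fiber product of the three virtual classes. Here $\mathcal N$ is the index bundle of the off-diagonal part of the linearized equations. (This is the familiar virtual localization formula; compare \cite{GP}.)

Let $a_i$ be the equivariant Chern class of the $i$-th universal line. Then $a=\sum a_i$, and $x_i=a_i+m_i$ is the usual degree two class on the $i$-th factor. Since $b_1(X)=0$, the off-diagonal operators are equivariantly homotopic to constant ones twisted by the universal lines. For $i\neq l$, the $L_i$-component of $\Psi_l$ contributes $D(\s_l\otimes L_i)$ to $\mathcal N$, twisted by a line with Chern class $a_i+m_l$. For $i<l$, the $(i,l)$-component of $A$ contributes $-\A(L_iL_l^{-1})$, twisted by a line with Chern class $a_i-a_l$. By (P1), we conclude that $\int_0h_\lambda=\pm Z(f)$ modulo $v^{n+1}$.

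\smallskip
Steps 2 and 3 and \eqref{eq:poly} show that $Z(f)$ is a polynomial modulo $v^N$ and $v^{n+1}$. Since $n$ is arbitrary, the theorem follows.
\end{proof}

\section{Proof of Theorem~\ref{thm:prime}}\label{sec:proof}

Let $X$ satisfy \eqref{eq:hyp}, and let $G=\Z_p$ act as in the theorem. The action has a fixed point, because $p$ does not divide the signature $-16$. Let $\s_0$ be the spin structure with its unique lift of order $p$, and let $S^\pm$ be its spinor bundles. If $c_1(\s)=K$, then $\sum k_j=2+K^2/8$ and $d(\s)=K^2/4$.

We apply Theorem~\ref{thm:loc} twice, with $N=\infty$ and with $N=2$.

\subsection{The index of the Dirac operator}

Let $\mathfrak B$ be the set of invariant classes $c_1(\s)$ with $\phi_\s\neq0$. By (P1) and (P2), it is finite and contains $0$.

\begin{Proposition}\label{prop:index}
Every nonzero element of $\mathfrak B$ has negative square. Moreover,
$$
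D(\s_0)=2\C_0,\qquad \phi_{\s_0}(P)=\SW(0)\,P(0).
$$
\end{Proposition}

\begin{proof}
Consider the elements of $\mathfrak B$ of maximal square, and let $K$ be a vertex of their convex hull. Then $K^2\geq0$. Choose $\s$ with $c_1(\s)=K$, and write $\phi=\phi_\s$, $e=e_\s$ and $D(\s)=\sum k_i\C_i$. We put $v=1$.

\smallskip\noindent
\emph{Step 1.}
On the manifold $X_n$ of Lemma~\ref{lem:blow}, take $\s_1=\s'$ and $\s_2=\s_3=\s''$, and let all $L_i$ be trivial. We claim that Theorem~\ref{thm:loc} applies with $N=\infty$.

Let $(L_i')$ be a splitting with all three orders finite. Write $L_i'=\alpha_i+\beta_i$, with $\alpha_i\in H^2(X;\Z)$ and $\beta_i$ in the negative definite summand. If $K+2\alpha_i$ were not invariant, it would be nonzero, and the order would be infinite by \eqref{eq:hyp} and the ordinary blow-up formula. So it is invariant, and (P4) gives $K+2\alpha_i\in\mathfrak B$. Since $\sum\alpha_i=0$,
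$$
\sum(K+2\alpha_i)^2=3K^2+4\sum\alpha_i^2=3K^2+8\ell-4\sum\beta_i^2\geq3K^2 .
$$
Hence all $\beta_i$ vanish, and all $K+2\alpha_i$ have maximal square. Their average is the vertex $K$, so all $\alpha_i$ vanish. This proves the claim.

\smallskip\noindent
\emph{Step 2.}
The progression $(j_k)$ takes every value infinitely often, so $\phi(Q_n\,\cdot\,)=0$ for large $n$. Take the largest $n$ with $\phi(Q_n\,\cdot\,)\neq0$, and put $j=j_n$. Then $\phi_{\s''}$ kills the multiples of $x+j$. So $\phi_{\s''}(P)=cP(-j)$ with $c\neq0$, and $j$ lies in the support of $\phi$. Write $D(\s'')=\sum k_i''\C_i$. Then $k_i-k_i''$ is the number of times that $i$ occurs among $j_0,\dots,j_{n-1}$, and $k''_j\geq2$.

Let $i$ be any element of the support of $\phi$. By the Chinese remainder theorem, there is an $f$ such that $\phi(f(x-2j)P(x))=P(-i)$ for all $P$. Put $y_l=m_l-m_1$. Then \eqref{eq:Z} becomes
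\begin{equation}\label{eq:Phi}
Z(f)=\Phi(y_2)\,\Phi(y_3)\,\Theta(y_2-y_3),\qquad
\Phi(y)=\frac{(y+j-i)^4}{e_{\s''}(y-i)\,e(-y-j)},
\end{equation}
where $\Theta$ is a nonzero rational function. A pole of $\Phi(y_2)$ cannot be cancelled by the other two factors. So $\Phi$ is a polynomial. Its order at $y=0$ gives
$$
k''_i+k_j\leq4\ \text{ if }i=j,\qquad k_i''+k_j\leq0\ \text{ if }i\neq j .
$$

Take $i=j$. Since $k_j\geq k_j''\geq2$, we get $k_j=k_j''=2$. Thus $j$ does not occur among $j_0,\dots,j_{n-1}$. Hence $n<p$, and no value occurs twice. If the support contained some $i\neq j$, we would have $k_i''\geq k_i-1\geq1$, which contradicts the second inequality. So the support is $\{j\}$. By (P3), $\phi(P)=c'P(-j)$ with $c'\neq0$.

\smallskip\noindent
\emph{Step 3.}
We now know that $\phi$ itself is a multiple of an evaluation. So \eqref{eq:Phi} also holds for $n=0$, with $i=j$ and $f=1$, and $y^4/\big(e(y-j)e(-y-j)\big)$ is a polynomial. This means that
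\begin{equation}\label{eq:k}
k_{j+t}+k_{j-t}\leq0\qquad\text{for all }t\neq0 .
\end{equation}
Summing over $t$ gives $2+K^2/8=\sum k_i\leq2$, so $K^2=0$. By (P1), $\SW(K)\equiv\phi(1)=c'\neq0$. By \eqref{eq:hyp}, $K=0$. Since $K$ was an arbitrary vertex, the first assertion follows.

Finally, take $\s=\s_0$. It is isomorphic to its conjugate, so $j=0$ by (P2), and $k_t=k_{-t}$. By \eqref{eq:k}, $k_t\leq0$ for $t\neq0$. These numbers sum to zero, so they all vanish.
\end{proof}

\subsection{The second Chern class of $S^+$}

\begin{Proposition}\label{prop:c2}
The equivariant Chern class $c_2^G(S^+)\in H^4_G(X;\Z)$ is pulled back from $H^4(BG;\Z)$.
\end{Proposition}

\begin{proof}
Let $\delta$ be an equivariant line bundle. Take
$$
\s_1=\s_0\otimes\delta^{-1},\quad \s_2=\s_3=\s_0,\qquad L_1=\delta,\quad L_2,\,L_3\text{ trivial}.
$$
For every splitting, the three classes $c_1(\s_i\otimes L_i')$ sum to zero, and they all vanish only for the principal one. So for any other splitting, at least two of them are nonzero. By \eqref{eq:hyp}, Theorem~\ref{thm:loc} applies with $N=2$.

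The bundle $\Lambda^0\oplus\Lambda^+$ complexifies to $S^+\otimes S^+$. Hence
$$
N(\delta):=2D(\s_0\otimes\delta)-\A(\delta)
$$
is the index of the Dirac operator twisted by $\delta\otimes(2-S^+)$. Its rank is $c_2(S^+)[X]=0$. By Proposition~\ref{prop:index}, $N(1)=0$ and $\phi_{\s_0}$ is a nonzero multiple of evaluation at $x=0$. Also $D(\s_0\otimes\delta^{-1})$ is the dual of $D(\s_0\otimes\delta)$. Therefore, with $y_l=m_l-m_1$,
$$
\frac{\pm Z(1)}{\SW(0)^3}=\frac1{e_{N(\delta)}(y_2)\,e_{N(\delta)}(y_3)}
\equiv1-c_1(N(\delta))\Big(\frac1{y_2}+\frac1{y_3}\Big)\pmod{v^2}.
$$
By Theorem~\ref{thm:loc}, $c_1(N(\delta))=0$ in $H^2(BG;\Z)=\Z/p$.

Let $\pi\colon X_B\to B$ be the projection, where $B=S^3/G$. We have $N(\delta)=N(\delta)-N(1)=\pi_!\big((\delta-1)(2-S^+)\big)$ in $K(B)$. The class $(\delta-1)(2-S^+)$ has skeletal filtration $6$ and leading term $c_1^G(\delta)c_2^G(S^+)$. On leading terms, the $K$-theoretic pushforward is integration along the fiber. Thus
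\begin{equation}\label{eq:pair}
\pi_*\big(c_1^G(\delta)\,c_2^G(S^+)\big)=0\quad\text{in }H^2(BG;\Z)=H^2(B;\Z).
\end{equation}

Put $\Lambda=H^2(X;\Z)$, and consider the spectral sequence $H^i(G;H^j(X;\Z))\Rightarrow H_G^{i+j}(X;\Z)$. The class $c_2^G(S^+)$ vanishes on the fiber. Since the action has a fixed point, $E_\infty^{2,2}=H^2(G;\Lambda)$, and every class in $\Lambda^G$ comes from an equivariant line bundle. By \eqref{eq:pair}, the image of $c_2^G(S^+)$ in $H^2(G;\Lambda)$ pairs trivially with $\Lambda^G$. Since $\Lambda$ is unimodular, Tate duality shows that the pairing $\hat H^2(G;\Lambda)\times\hat H^0(G;\Lambda)\to\Z/p$ is perfect. So this image is zero. As $X$ has no odd cohomology, the class lies in $E^{4,0}_\infty$.
\end{proof}

\subsection{Completion of the proof}

Let $g$ generate $G$. At a fixed point with tangent weights $(a,b)$, the fiber of $S^+$ is $\C_\epsilon\oplus\C_{-\epsilon}$, where $2\epsilon=a+b$ in $\F_p$. The restriction of $c_2^G(S^+)$ to the point is $-\epsilon^2v^2$. By Proposition~\ref{prop:c2}, $\pm\epsilon$ is the same at all fixed points, including those on fixed surfaces. We must show that $\epsilon=0$. Suppose not, and put $\eta=e^{2\pi i\epsilon/p}$.

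Let $F$ be a fixed surface. It is orientable, since $p$ is odd. We have $S^+|_F=\mathcal L\oplus\mathcal L^{-1}$, where $\mathcal L^2$ is the tensor product of the tangent and normal line bundles. So $\mathcal L$ has weight $\pm\epsilon$ and degree
$$
d_F=\tfrac12\big(F\cdot F+\chi(F)\big).
$$
The component of $c_2^G(S^+)|_F$ in $H^2(BG;\Z)\otimes H^2(F;\Z)$ is $\mp2\epsilon d_Fv$. By Proposition~\ref{prop:c2}, $p$ divides $d_F$. Since $\SW(0)\neq0$, the adjunction inequality \cite{KM} gives $F\cdot F\leq\max(0,-\chi(F))$, so $d_F\leq1$. Hence $d_F\leq0$.

We now compare the Lefschetz formulas \cite{AB1,AS} for the Dirac operator and for the Dirac operator twisted by $S^+$. At an isolated fixed point, the second local term is $\eta+\eta^{-1}$ times the first. On $F$, let $\mathsf t$ and $\mathsf n$ be the Euler classes of the tangent and normal bundles, and let $\theta$ be the normal rotation angle, chosen so that $e^{i\theta/2}=\eta^{\pm1}$. The two local terms are
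$$
\int_F\frac1{2\sinh\frac{i\theta+\mathsf n}2}
\qquad\text{and}\qquad
\int_F\frac{2\cosh\frac{i\theta+\mathsf n+\mathsf t}2}{2\sinh\frac{i\theta+\mathsf n}2}.
$$
The second equals $\eta+\eta^{-1}$ times the first, plus $d_F$. The index of the twisted operator is $\A(1)=4\C_0$, and that of the Dirac operator is $2\C_0$ by Proposition~\ref{prop:index}. Taking traces of $g$, we find
$$
4=2(\eta+\eta^{-1})+\sum_Fd_F<4,
$$
a contradiction.

So $\epsilon=0$. All fixed points are therefore of symplectic type, and in particular isolated. Their number is $\varepsilon(p)=24/(p+1)$ by Lemma~\ref{lem:count} below, which uses only the Lefschetz and $G$-signature formulas. This proves Theorem~\ref{thm:prime}.\qed

\begin{Remark}
We use rank three because of \eqref{eq:codim}. For $\U(2)$ with two spinors, the bubbling strata would have the same expected dimension as the top stratum.
\end{Remark}

\section{Applications}\label{sec:app}

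We now pass from groups of prime order to arbitrary finite groups. Throughout, $G$ is a finite group acting smoothly, effectively and $H^+$-trivially on $X=K3$.

\subsection{Counting fixed points}

The next lemma is valid on any homotopy $K3$ surface.

\begin{Lemma}\label{lem:count}
Let $g\in G$ have order $n>1$ and isolated fixed points, with weights $(a_x,b_x)$ modulo $n$. Then
\begin{equation}\label{eq:eight}
\sum_{x\in X^g}\Big(1-\cot\frac{\pi a_x}n\cot\frac{\pi b_x}n\Big)=8 .
\end{equation}
If all fixed points are of symplectic type, then there are $\varepsilon(n)$ of them.
\end{Lemma}

\begin{proof}
The left side of \eqref{eq:eight} is the sum of the Lefschetz number and the $g$-signature. This sum is $2+2\tr(g|H^+)=8$. A point of symplectic type contributes $\csc^2(\pi a_x/n)$. Apply the formula to all $g^k$ with $k$ prime to $n$. The average of $\csc^2(\pi k/n)$ over such $k$ is $\frac n3\prod_{p\mid n}(1+\frac1p)=8/\varepsilon(n)$, by M\"obius inversion of $\sum_{k=1}^{n-1}\csc^2(\pi k/n)=(n^2-1)/3$.
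\end{proof}

\subsection{Elements of odd order}

\begin{Proposition}\label{prop:odd}
If $p$ is an odd prime, then $G$ has no element of order $p^2$.
\end{Proposition}

\begin{proof}
Suppose that $g$ has order $p^2$, and put $z=g^p$. By Theorem~\ref{thm:prime}, $X/\langle z\rangle$ has $q=24/(p+1)$ singular points, all of type $A_{p-1}$. At a fixed point of $g$, choose linear complex coordinates in which $g$ is diagonal; then $z\in\SU(2)$. At the other fixed points of $z$, choose such coordinates for $z$ compatibly with $g$. Let $Y$ be the resulting minimal resolution of $X/\langle z\rangle$. Then $g$ induces a smooth $H^+$-trivial action of $\Z_p$ on $Y$.

The manifold $Y$ is simply connected, because $z$ has a fixed point. It is spin, because $\s_0$ descends to the complement $Y_0$ of the singular points, the $A_{p-1}$-plumbings are spin, and $L(p,p-1)$ has a unique spin structure. Also $b_+(Y)=3$ and $\chi(Y)=(24-q)/p+pq=24$. So $Y$ is a homotopy $K3$ surface.

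We check \eqref{eq:hyp} for $Y$. Let $\ft$ be a $\Spinc$-structure on $Y$ with $d(\ft)\geq0$, that is, with $c_1(\ft)^2\geq0$. Its restriction to $Y_0$ pulls back and extends to a $\langle z\rangle$-$\Spinc$-structure $\s$ on $X$. Both $Y$ and the orbifold $X/\langle z\rangle$ are obtained from $Y_0$ by filling lens spaces with pieces that have $b_1=b_+=0$. We use the gluing theorem along lens spaces \cite{FS,Man}, whose neck-stretching takes place away from the cone points. The relative invariant of each filling is an inclusion of spheres whose cokernel is a complex representation of $S^1$, and this cokernel is zero for a cone. As in the blow-up formula, it follows that
$$
\SW(Y,\ft)=\pm\overline{\SW}_0(\s).
$$

Suppose that this number is nonzero modulo $p$. Then $\phi_\s\neq0$ by (P3). Let $\gamma$ be the component of $c_1(\ft)$ in the negative definite span of the exceptional curves. Then
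$$
c_1(\s)^2=p\,\big(c_1(\ft)^2-\gamma^2\big)\geq0 .
$$
By Proposition~\ref{prop:index}, $c_1(\s)=0$. So $c_1(\ft)=\gamma$, and $c_1(\ft)^2\geq0$ forces $c_1(\ft)=0$. Conversely, if $\ft$ is the spin structure, then $\s=\s_0$. In this case $\overline{\SW}_0(\s_0)\equiv\phi_{\s_0}(1)\neq0$ by (P3) and Proposition~\ref{prop:index}. This proves \eqref{eq:hyp} for $Y$.

By Theorem~\ref{thm:prime}, all fixed points of $g$ on $Y$ are of symplectic type. Let $x\in X^g$. The form $dz_1\wedge dz_2$ at $x$ extends to a nowhere vanishing holomorphic form near the exceptional chain over $x$. The map $g$ multiplies this form by $\det(g|T_xX)$, and it fixes the nodes of the chain. So this determinant is $1$, and $x$ is of symplectic type.

By Lemma~\ref{lem:count}, $g$ has $24/\big(p(p+1)\big)$ fixed points on $X$. This forces $p=3$, with two fixed points. But $g$ permutes the six fixed points of $z$ in orbits of size one or three, a contradiction.
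\end{proof}

\subsection{Elements of $2$-power order}

By \cite[\S1]{FL}, an $H^+$-trivial smooth involution of $K3$ has eight isolated fixed points. They are automatically of symplectic type.

Suppose that all fixed points of an element $h$ of order $n=2^k$ are of symplectic type. A lift $\hat h$ to the spin structure acts on each $S_x^+$, $x\in X^h$, by a sign $\epsilon_x$. It satisfies $\hat h^n=1$, and by \cite{AB1},
\begin{equation}\label{eq:spin}
\tr\big(\hat h\mid\operatorname{ind}D\big)=\sum_{x\in X^h}\frac{\epsilon_x}{|1-e^{2\pi ia_x/n}|^2}.
\end{equation}
We call $\hat h$ \emph{good} if all $\epsilon_x$ equal $1$. For $n=2$, the existence of a good lift is the constraint used in \cite[\S5(v)]{Na}.

\begin{Proposition}\label{prop:two}
Let $h\in G$ have order $n=2^k>1$. Then $n\leq8$, and all fixed points of $h$ are of symplectic type. If $n\leq4$, then $h$ has a good lift.
\end{Proposition}

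\begin{proof}
We use induction on $k$. Because of the quaternionic structure, the $\hat h$-invariant part of $\operatorname{ind}D$ has even complex dimension $k_0$. If $n=2$, then $k_0=1+\frac18\sum\epsilon_x$, with eight terms. So all $\epsilon_x$ are equal, and one of $\pm\hat h$ is good.

Let $n=4$ or $8$. Then $\hat h^2$ is, up to sign, the good lift of $h^2$. So it acts on all $S_x^+$, $x\in X^h$, by the same sign, and this sign is $e^{2\pi i(a_x+b_x)/n}$. Thus either $a_x+b_x\equiv0$ at all fixed points, or $a_x+b_x\equiv n/2$ at all fixed points. In the second case, every term of \eqref{eq:eight} vanishes, which is absurd. So all fixed points are of symplectic type, and $\hat h^2$ is good. If $n=4$, there are four fixed points, and \eqref{eq:spin} gives $k_0=1+\frac14\sum\epsilon_x$. Again all $\epsilon_x$ are equal.

Let $n=16$. Each fixed point has $a_x+b_x\equiv0$ or $8$, and the points of the second kind contribute zero to \eqref{eq:eight}. Averaging as in Lemma~\ref{lem:count} shows that there is exactly $\varepsilon(16)=1$ point of the first kind. Then $\csc^2(\pi a/16)=8$, so $2\cos(\pi a/8)=3/2$. This is impossible, since the left side is an algebraic integer.
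\end{proof}

\subsection{Sylow $2$-subgroups}

A \emph{root} is a class of square $-2$ in $\Lambda=H^2(X;\Z)$.

\begin{Lemma}\label{lem:neg}
No element of $G$ of $2$-power order sends a root to its negative.
\end{Lemma}

\begin{proof}
Suppose that $h$ has order $n\in\{2,4,8\}$ and $h^*\alpha=-\alpha$ for a root $\alpha$. Let $L$ be the line bundle with $c_1(L)=\alpha$, with a connection whose curvature is harmonic. Then $h$ lifts to a conjugate-linear isometry $\tilde h$ of $L$ which preserves the connection. An antiunitary map of a complex line is an involution. So $\tilde h^2$ is the identity over $X^h\neq\emptyset$, and hence $\tilde h^n=1$.

Let $\hat h$ be a lift to the spin structure. Its nontrivial even powers are good lifts, by Proposition~\ref{prop:two}. Put $\gamma=\hat h^2\otimes\tilde h^2$. It acts on the index of the Dirac operator twisted by $L$, which has rank $2+\alpha^2/2=1$. If $\mathsf j$ is the quaternionic structure on spinors, then $\mathsf j\hat h\otimes\tilde h$ is conjugate-linear, commutes with this operator, and has square $-\gamma$. So the $\gamma$-invariant part of the index has even dimension $k_0$.

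We compute $k_0$ from \eqref{eq:spin}, with each term multiplied by the eigenvalue on $L_x$. Note that the eigenvalues at $x$ and $hx$ are complex conjugates.

If $n=2$, then $\gamma=1$ and $k_0=1$.

If $n=4$, then $\tilde h^2$ has eigenvalue $1$ at the four points of $X^h$. The other four fixed points of $h^2$ form two $h$-orbits, with eigenvalues $\pm1$. So $\tr\gamma\in\{0,1,2\}$. Since $k_0=(1+\tr\gamma)/2$ is an integer, $k_0=1$.

If $n=8$, then $\tilde h^2$ has eigenvalues $1,1,\zeta,\bar\zeta$ at the four fixed points of $h^2$, with $\zeta^4=1$. The remaining four fixed points of $h^4$ form one $h$-orbit, on which $\tilde h^4$ has an eigenvalue $\xi=\pm1$. Hence
$$
4k_0=1+2\tr\gamma+\tr\gamma^2=1+(2+\zeta+\bar\zeta)+\tfrac12(1+\zeta^2)+\xi .
$$
For $\zeta=1$, $-1$ and $\pm i$, the right side is $6+\xi$, $2+\xi$ and $3+\xi$ respectively. So again $k_0=1$.

In each case $k_0$ is odd, a contradiction.
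\end{proof}

\begin{Lemma}\label{lem:roots}
If $P\subset G$ is a $2$-group, then the negative definite lattice $(\Lambda^P)^\perp$ contains no root.
\end{Lemma}

\begin{proof}
Let $\mathcal R$ be the root system of this lattice, and let $V$ be its real span. We show by induction on $|H|$ that, for every subgroup $H\subset P$, no element of $\mathcal R$ is orthogonal to $V^H$. Since $V^P=0$, this proves the lemma. The case of the trivial group is clear.

Let $H'\subset H$ have index two, and let $g\in H\setminus H'$. Suppose that $\alpha\in\mathcal R$ is orthogonal to $V^H$. Its orthogonal projection $\beta$ to $V^{H'}$ is nonzero by induction, and $g\beta=-\beta$.

Let $\mathcal R'$ be the subsystem of roots whose projection to $V^{H'}$ is a multiple of $\beta$. None of these multiples is zero. The roots with a positive multiple form a positive system, which is preserved by $H'$ and reversed by $g$. The sums over the distinct $H'$-orbits of simple roots are linearly independent, and they all lie in $\R\beta$. So there is only one orbit. Hence $H'$ permutes the irreducible components of $\mathcal R'$ transitively, and therefore also their highest roots. The element $g$ sends a highest root to the negative of a highest root. Composing with an element of $H'$, we obtain an element which sends a root to its negative. This contradicts Lemma~\ref{lem:neg}.
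\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

A \emph{Mathieu representation} of a finite group is a $24$-dimensional representation in which every element of order $n$ has trace $\varepsilon(n)$. We use Mukai's theorem in the following form.

\begin{Theorem}[\cite{Mu}; see also {\cite[\S1]{DK}} and {\cite[Theorem 2.2]{Zh}}]\label{thm:Mukai}
For a finite group $H$, the following are equivalent.
\begin{enumerate}
\item $H$ acts faithfully by symplectic automorphisms on a complex $K3$ surface.
\item $H$ is isomorphic to a subgroup of $M_{23}$ with at least five orbits on the $24$ letters.
\item $H$ has a Mathieu representation $V$ over $\Q$ with $\dim V^H\geq5$, and its Sylow $2$-subgroups can be embedded in $M_{23}$.
\end{enumerate}
For an action as in {\rm(1)}, the rational cohomology is a Mathieu representation.
\end{Theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
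Let $g\in G$ have order $n>1$, and let $x\in X^g$. By Theorem~\ref{thm:prime} and Propositions~\ref{prop:odd} and \ref{prop:two}, every power of $g$ of prime power order acts trivially on $\Lambda_x^+$. These powers generate $\langle g\rangle$, so $x$ is of symplectic type. Lemma~\ref{lem:count} now gives (1).

By the Lefschetz formula, $H^*(X;\Q)$ is a Mathieu representation. In particular, $G$ acts faithfully on $\Lambda$. The invariant subspace has dimension at least $5$, since $G$ acts trivially on $H^0$, $H^4$ and $H^+$.

Let $P$ be a Sylow $2$-subgroup. It fixes a positive definite $3$-plane pointwise, and $(\Lambda^P)^\perp$ contains no root by Lemma~\ref{lem:roots}. Under these conditions, the Torelli theorem realizes $P\subset\mathrm O(\Lambda)$ by automorphisms of a complex $K3$ surface \cite[Theorem 1.2]{FL}. This action is $H^+$-trivial, hence symplectic. By Theorem~\ref{thm:Mukai}, $P$ embeds in $M_{23}$.

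Thus $G$ satisfies condition (3) of Theorem~\ref{thm:Mukai}. This gives (2), and also a symplectic action of $G$ on a complex $K3$ surface. The two representations on rational cohomology have the same character, which proves (3).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:all}]
Let $\Gamma$ be a finite group of diffeomorphisms of $K3$. It preserves the orientation, because the signature is nonzero. By a theorem of Donaldson, it also preserves the orientation of $H^+$ (see \cite[\S1.1]{FL}). Apply Theorem~\ref{thm:main} to the kernel $G$ of $\Gamma\to\SO(H^+)=\SO(3)$. An element which acts trivially on $H^2$ lies in $G$, and is therefore trivial.

If $\Gamma$ is nonabelian and simple, then either $\Gamma=G$, or $\Gamma\subset\SO(3)$ and $\Gamma\cong A_5$. The nonabelian simple groups in Mukai's list are $A_5$, $A_6$ and $\mathrm{PSL}_2(\F_7)$, and all three act holomorphically.
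\end{proof}

\begin{Remark}
Theorem~\ref{thm:main} determines the groups, their local representations and their rational cohomology. It does not determine the integral $G$-lattice $\Lambda$. In particular, we have not excluded roots in $(\Lambda^G)^\perp$ for $G=\Z_3$, $\Z_5$ or $\Z_7$. Nor do we claim that a smooth action is conjugate to a holomorphic one. The question in \cite{FL} whether every finite group of diffeomorphisms of $K3$ preserves a Ricci-flat metric remains open.
\end{Remark}

\end{document}
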